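# Near-critical random-cluster interfaces: absolute continuity and a threshold at κ = 40/7

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the critical and near-critical laws of the planar random-cluster interface for $1<q<4$. Let $q_*=(5-\sqrt5)/2$, which corresponds to $\kappa=40/7$. For $q>q_*$, the density of one law with respect to the other has all moments bounded uniformly in the mesh. Hence every near-critical scaling limit is mutually absolutely continuous with SLE$_\kappa$. For $q<q_*$, the two lattice laws are asymptotically singular.

## 1. Introduction

### 1.1 The problem and previous results

Makarov and Smirnov [MS, Question 4.6] asked whether massive and ordinary SLE$_\kappa$ are singular for $\kappa>4$ and, if not, for which perturbations they are mutually absolutely continuous. The basic lattice examples with $4<\kappa\le6$ are random-cluster (FK) interfaces at near-critical edge weight. The best previous results are these.

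- For percolation ($\kappa=6$), near-critical interfaces are singular with respect to SLE$_6$ (Nolin and Werner [NW]).
- For the Ising spin interface ($\kappa=3$), absolute continuity holds under a magnetic perturbation (Papon [Pap]). Feng [Fe] proved it for the thermal perturbation in a square, with all moments of the density.
- For FK-Ising ($q=2$, $\kappa=16/3$), Garban and Kupiainen [GK] proved that the whole near-critical configuration is singular. They conjectured that the interface is absolutely continuous [GK, Conjecture 2].
- Building on Park [Par], the preprint [O1] proves that the near-critical FK-Ising interface converges to a massive SLE$_{16/3}$ whose drift has locally finite energy. This is a local form of absolute continuity. It relies on the fermionic observable, which is special to $q=2$.

We treat the FK family $1<q<4$, including non-integer $q$.

### 1.2 Results

Fix $q\in(1,4)$ and put
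$$p_c=\frac{\sqrt q}{1+\sqrt q},\qquad \kappa=\frac{4\pi}{\arccos(-\sqrt q/2)},\qquad \iota=\frac{3\kappa}8-1,\qquad \chi=1-\frac\kappa8 .$$

Let $\Omega$ be a Jordan domain bounded by edges of $\mathbb Z^2$. Fix a *wired* arc of $\partial\Omega$ with lattice endpoints; it may be empty or the whole boundary. Freeze the edges of the wired arc of $n\Omega$ open, and freeze the edges not contained in $n\overline\Omega$ closed. On the set $E$ of remaining edges let
$$P_p(\omega)\propto\Big(\frac p{1-p}\Big)^{H(\omega)}q^{k(\omega)},\qquad H=\sum_{e\in E}\omega_e,$$
where $k$ counts clusters in $n\overline\Omega$. Write $P_c=P_{p_c}$. In the *Dobrushin case* the wired arc has two distinct endpoints, neither of them a corner, and $\gamma$ is the medial interface between them.

Let $\Lambda_R(x)=x+[-R,R]^2$. The *mixing rate* $\Delta_p(R)$ is the difference between the wired and free probabilities in $\Lambda_R(0)$ that a fixed edge at the origin is open. Put $\Delta=\Delta_{p_c}$ and $W(R)=R^2\Delta(R)$. For a fixed, arbitrary $M$, the *window* is
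$$\mathcal W_n=\{p\in[\tfrac14,\tfrac34]:|p-p_c|\le M/W(n)\}.$$
By [DM], the correlation length is of order $n$ exactly when $|p-p_c|\asymp1/W(n)$. For $q=2$, $W(n)\asymp n$.

**Theorem 1.** Consider the Dobrushin case.

1. Let $q>q_*$, and let $Z_{n,p}$ be the density of the law of $\gamma$ under $P_p$ with respect to its law under $P_c$. For every real $s$,
$$\sup_n\sup_{p\in\mathcal W_n}E_c[Z_{n,p}^{\,s}]<\infty .$$
For $p_n\in\mathcal W_n$, the laws of $\gamma/n$ are tight in the uniform metric modulo reparametrisation. Every subsequential limit is mutually absolutely continuous with chordal SLE$_\kappa$, and its density has all positive and negative moments.
2. Let $q<q_*$ and $|p_n-p_c|\ge1/(MW(n))$. Then the total variation distance between the laws of $\gamma$ under $P_{p_n}$ and $P_c$ tends to $1$.

Part 1 proves Conjecture 2 of [GK] in these domains. It also answers the singularity question of [MS] negatively for every $\kappa\in(4,40/7)$.

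It follows from a general criterion. An *exploration* queries edges of $E$ one at a time. It chooses the next edge, or stops, as a function of the previous answers. Let $S$ be the queried set and $\mathcal F_S$ the σ-field generated by the answers.

Let $x_e$ be the lower or left endpoint of $e$. A *square* of dyadic side $r$ is a set $Q=x_Q+[0,r)^2$, with $x_Q\in r\mathbb Z^2$, that contains some $x_e$ with $e\in E$. Let $R_0$ be the least dyadic number that is at least $\operatorname{diam}(n\Omega)$. Let $N_r$ count the squares of side $r$ containing some $x_e$ with $e\in S$.

**Theorem 2.** Let $q>q_*$ and $D<2(2-\iota)$. Suppose that an exploration is given for each $n$, and that
$$V=1+\sum_{r\le R_0\text{ dyadic}}(r/n)^DN_r$$
satisfies $\sup_nE_c[e^{tV}]<\infty$ for every $t$. Then each positive or negative moment of $dP_p/dP_c$ on $\mathcal F_S$ is bounded, uniformly in $n$ and $p\in\mathcal W_n$.

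Moreover, let $X_n$ be $\mathcal F_S$-measurable elements of a Polish space whose $P_c$-laws converge to $\nu$. For $p_n\in\mathcal W_n$, their $P_{p_n}$-laws are tight. Every subsequential limit has a density with respect to $\nu$ with all positive and negative moments.

**Corollary 3.** The conclusions of Theorem 2 hold

- for $q=2$, with fully wired boundary, for the entire boundary cluster, and hence jointly for all outermost loops;
- for $2<q<4$, for the entire configuration.

So the singularity found in [GK] cannot be seen on the outermost loops. The second item gives the absolute continuity asserted in [GK, Conjecture 3] at $q=3$, for subsequential limits and with the window normalised by $W(n)$.

**Scope.** For $q=2$, all inputs are published. For $q\ne2$, we use the critical convergence theorem [O2] and the value of the mixing-rate exponent [LWZ, Pei], which are preprints. We do not prove uniqueness of the near-critical limit, and we do not treat $q=q_*$ or $q=4$. Theorem 1(2) concerns lattice laws. It shows that the moment bound in part 1 has the optimal range, but it does not prove that the continuum limits are singular.

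### 1.3 Method

Papon [Pap] writes the density of the interface law as a conditional expectation of the exponential tilt. She bounds its moments by Jensen's inequality, and uses these bounds to transfer information from the critical scaling limit.

For the thermal tilt with $q\le2$, Jensen's inequality loses too much, because $H/W(n)$ has diverging variance. We therefore first split $H$ into local, conditionally centred pieces. Pieces that the exploration does not touch vanish under the conditioning. Papon's argument then applies to the remaining ones.

The role of the queried set is in the spirit of revealment [SS]. The threshold comes from comparing the dimension of the curve with twice the thermal exponent, as in [NW]:
$$q>q_*\iff\kappa<\tfrac{40}7\iff2-\chi<2(2-\iota)\iff\iota<1+\tfrac\chi2. \tag{1}$$

## 2. Inputs and conventions

We use the FKG inequality, the domain Markov property, duality, and monotonicity in $p$ and in boundary conditions. Let $\phi_p$ be the infinite-volume measure and $L(p)$ the characteristic length of [DM].

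Let $A(x;r,R)$ be the set of edges in $\Lambda_R(x)$ but not in $\Lambda_r(x)$. Its *buffer* is $A(x;r/2,2R)$. Its *exterior* is the set of all edges outside the buffer, including those in the hole. A *crossing* joins the inner and outer boundaries. We ignore changes of radii by $O(1)$, such as those caused by passing to the dual lattice.

Let $T(x;r,R)$ be the event that $\omega$ restricted to $A(x;r,R)$ has at least two distinct crossing clusters. Let $\pi_2(r,R)$ be the $\phi_{p_c}$-probability that $A(0;r,R)$ has both an open and a dual crossing.

**(F1) RSW and mixing** [DM, §2]. Let $2R\le L(p)$. Given all edges outside $A(x;R,2R)$, an open circuit in this annulus has probability at least $c$, and so does a dual circuit. Conditioning on the exterior of $A(x;r,R)$ changes the probability of any event in that annulus by at most a constant factor.

**(F2) Stability** [DM, Theorem 1.4]. For a quad of fixed lattice-polygonal shape and size $R$, the crossing probabilities under $\phi_p$ and $\phi_{p_c}$ differ by at most $C(R/L(p))^c$.

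**(F3) Scaling** [DM, Theorems 1.6 and 1.13]. We have $\Delta_p(R)\asymp\Delta(R)$ for $R\le L(p)$, and $|p-p_c|\,W(L(p))\asymp1$.

**(F4) Arm separation** [DMT]. At $p_c$, two-arm and four-arm probabilities are quasi-multiplicative. At constant cost, the arms can be extended along prescribed disjoint macroscopic corridors up to the boundary, uniformly in boundary conditions.

**(F5) Four arms** ([DM, Theorem 1.6(ii),(iv)] with (F4)). For some $c_4>0$,
$$\phi_{p_c}(T(0;r,R))\le C(r/R)^{c_4}\Delta(R)/\Delta(r).$$

**(F6) Critical limit.** Under $P_c$, $\gamma/n$ converges to SLE$_\kappa$. This is [CDHKS] for $q=2$ and [O2] in general.

**(F7) Exponents.** Uniformly in $r\ge1$, as $R/r\to\infty$,
$$\Delta(R)/\Delta(r)=(r/R)^{\iota+o(1)},\qquad\pi_2(r,R)=(r/R)^{\chi+o(1)}.$$

For $q=2$, the first formula follows from $\Delta(R)\asymp1/R$ [DM]. In general it is derived in [Pei], using [LWZ], from the whole-plane loop convergence in [O2].

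The second formula follows by the argument of [SW]. By (F4), $\pi_2(r,Kr)$ is comparable to the probability that the interface between opposite midpoints of $\Lambda_{2Kr}$ meets $\Lambda_r$. By (F6) and the SLE one-point estimate [Bef], this is comparable to $K^{-\chi}$ for $r\ge r_0(K)$, with constants independent of $K$. Quasi-multiplicativity concludes.

**Parameters.** In Sections 3–6, $q>q_*$. By (1), we can fix
$$0<\alpha<\chi/2,\qquad\iota<a<b<\min(\iota+c_4,\,1+\alpha),\qquad y=2-a,$$
with $a$ so close to $\iota$ that $D<2y$. By (F3) and (F7), for $p\in\mathcal W_n$ and its dual parameter $p^*$,
$$L(p),L(p^*)\ge cn,\qquad\Delta_p(r)\le C\Delta(n)(n/r)^a\quad(r\le R_0). \tag{2}$$
Constants never depend on $n$ or on $p\in\mathcal W_n$.

**Multiplication over scales.** Suppose an annulus event implies the same event in each concentric sub-annulus. Suppose also that, for one dyadic $K$ and all dyadic $2\le\rho\le\rho_0$, its probability in $A(x;\rho,K\rho)$ given the exterior is at most $(4K)^{-\beta}$. Then its probability in $A(x;r,R)$ given the exterior is at most $C(r/R)^\beta$ whenever $R\le C'\rho_0$. Here $C$ depends only on $K,\beta,C'$. To see this, use inner radii in geometric progression with ratio $4K$; the buffers are then disjoint.

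## 3. Counting squares with arms

The *special points* are the corners of $n\Omega$ and the endpoints of its wired arc. Using the sup norm, put
$$d(x)=1+\operatorname{dist}(x,\partial(n\Omega)),\qquad s(x)=1+\operatorname{dist}(x,\text{special points}).$$

Let $\sigma\ge0$ and $0<\beta<\min(2,1+\sigma)$. For $r\le R$, let $d'$ and $s'$ be the points of $[r,R]$ nearest to $d(x)$ and $s(x)$, and define
$$f_{\beta,\sigma}(x;r,R)=(r/d')^\beta(d'/s')^\sigma .$$
This weight decays with exponent $\beta$ at bulk scales, with exponent $\sigma$ at flat-boundary scales, and not at all beyond $s(x)$. It satisfies $f(x;r,R)f(x;R,R')=f(x;r,R')$ and $f(x;r,2r)\asymp1$. Moreover,
$$\sum_{x\in r\mathbb Z^2\cap\Lambda_{2R}(z)}f_{\beta,\sigma}(x;r,R)\le C(R/r)^{2-\beta}. \tag{3}$$
Indeed, for dyadic $1\le u\le v\le R/r$, at most $Cuv$ of these points have $d'\le ur$ and $s'\le vr$. The sum is therefore at most
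$$C\sum_v v^{1-\sigma}\sum_{u\le v}u^{1+\sigma-\beta}\le C\sum_vv^{2-\beta}.$$

Call events $\mathcal E(x;r,R)$ an *arm family of type* $(\beta,\sigma)$ if:

- each depends only on $A(x;r,R)$, and is certain when $r=R$;
- each implies the corresponding event in every concentric sub-annulus;
- each has probability at most $Cf_{\beta,\sigma}(x;r,R)$ given the exterior.

The next lemma uses a moment method in the style of [Ki].

**Lemma 4.** For such a family and dyadic $r\le R$, let $N$ count the points $x\in r\mathbb Z^2\cap\Lambda_R(z)$ for which $\mathcal E(x;2r,2R)$ occurs. Put $\mu=(R/r)^{2-\beta}$. For every $t>0$,
$$E\big[e^{tN/\mu}\mid\text{edges outside }\Lambda_{5R}(z)\big]\le C_t .$$

*Proof.* All probabilities are conditional as in the statement. Fix a set $X$ of $m$ of the grid points. Choose $X=X_r\supset X_{2r}\supset\dots\supset X_R$, where $X_{2\rho}$ is a maximal subset of $X_\rho$ with pairwise distances at least $2\rho$. Every point of $X$ is within $2\rho$ of $X_\rho$. Let $\rho(x)$ be the largest $\rho$ with $x\in X_\rho$.

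Call a pair $(x,\rho)$ with $2r\le\rho\le\rho(x)$ *good* if $\rho\ge32r$ and no other point of $X_{\rho/32}$ is within $32\rho$ of $x$.

At most $Cm$ pairs are bad. Those with $\rho<32r$ or $\rho>R/64$ number $O(m)$. For any other bad pair, $x$ and its witness cannot both lie in $X_{64\rho}$. So one of them, $v$, has $\rho/32\le\rho(v)\le32\rho$. Each $v$ arises boundedly often, because $X_\rho$ is $\rho$-separated.

Attach the annulus $A(x;\rho,2\rho)$ to each good pair. Two good pairs $(x,\rho)$ and $(x',\rho')$, with $x\ne x'$ and $\rho'\le\rho$, have disjoint buffers. This is clear if $|x-x'|>8\rho$. Otherwise, $x'$ is within $\rho/16$ of a point of $X_{\rho/32}$, which must be $x$. Also $x'\notin X_{\rho/32}$, so $\rho'\le\rho/64$. Thus the buffer at $x'$ lies in $\Lambda_{\rho/8}(x)$.

Merge each maximal run of consecutive good scales at one centre into a single annulus. This gives at most $Cm$ annuli, each lying in the exterior of all the others. Each bad pair costs a constant factor, so
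$$P\Big(\bigcap_{x\in X}\mathcal E(x;2r,2R)\Big)\le C^m\prod_{x\in X}f(x;r,\rho(x)).$$

Sum over $X$ by choosing the layers $\{x:\rho(x)=\rho\}$, of sizes $m_\rho$, in decreasing order of $\rho$. For $\rho<R$, the layer lies within $2\rho$ of $X_{2\rho}$, which has at most $C\min(m,(R/\rho)^2)$ points. By (3), the total weight of the positions available for layer $\rho$ is at most
$$\mu_\rho=C\min\big(m,(R/\rho)^2\big)(\rho/r)^{2-\beta}.$$
This also holds for $\rho=R$. Since $\sum_\rho\mu_\rho\le C\mu m^{\beta/2}$,
$$E\binom Nm\le C^m\sum_{\sum m_\rho=m}\ \prod_\rho\frac{\mu_\rho^{m_\rho}}{m_\rho!}\le\big(C\mu m^{\beta/2-1}\big)^m .$$
Finally, $Ee^{tN/\mu}=\sum_m(e^{t/\mu}-1)^mE\binom Nm$. This is bounded because $e^{t/\mu}-1\le te^t/\mu$ and $\beta<2$. ∎

We will use the following consequence of convexity. If variables $U_j\ge0$ have each exponential moment bounded uniformly in $j$, then so does $\sum_jw_jU_j$, for weights $w_j\geq 0$ with bounded sum.

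## 4. Boundary estimates

Let $U(r,R)$ be the upper half of $A(0;r,R)$. The next lemma also applies to its lattice translates and rotations.

**Lemma 5.** Let $p\in\mathcal W_n$ and $R\le Cn$. Given the exterior of $A(0;r,R)$, each of the following has probability at most $C(r/R)^\alpha$.

- (a) An open crossing of $U(r,R)$, when the domain in $\Lambda_{2R}$ is the upper half-plane with free boundary.
- (b) A dual crossing of $U(r,R)$, when that boundary is wired.
- (c) Both an open and a dual crossing of $U(r,R)$, when $\Lambda_{2R}$ has no frozen edge.

*Proof.* Fix $\chi'\in(2\alpha,\chi)$ and a large dyadic $K$. By multiplication over scales, it suffices to prove the bound $CK^{-\chi'/2}$ for $R=Kr$ and $r\le c_Kn$, with $C$ independent of $K$. Choose $c_K$ so small that the errors in (F2), at $p$ and at $p^*$, are at most $\eta=K^{-\chi'}$.

The event in (c) is determined by two quad crossings of $U(r,Kr)$. A monotone coupling of $\phi_p$ and $\phi_{p_c}$ bounds its $\phi_p$-probability by $CK^{-\chi'}+2\eta$. Now apply (F1).

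For (a), let $G$ be the open crossing event. Let $u$ be its probability under the free measure on the upper half of $\Lambda_{2Kr}$. Let $G'$ be the event that the image of $U(r,Kr)$ under $z\mapsto(\frac12,-\frac12)-z$ has a dual crossing. This event depends only on edges outside the upper half-plane. Comparison of boundary conditions gives
$$u\le\phi_p(G),\qquad u\,\phi_p(G')\le\phi_p(G\cap G').$$
By duality, $\phi_p(G')=\phi_{p^*}(G)\ge\phi_p(G)-2\eta$. By the monotone coupling,
$$\phi_p(G\cap G')\le\phi_{p_c}(G\cap G')+2\eta\le CK^{-\chi'}.$$
Hence $u^2\le CK^{-\chi'}$.

Now condition on an arbitrary exterior. Let $\mathcal C$ be the event that $A(0;r/2,r)$ and $A(0;Kr,2Kr)$ both contain dual circuits, counting frozen closed edges as dual-open. By (F1) and monotonicity, $P(\mathcal C\mid G)\ge c$. Between the innermost and outermost such circuits, the law is a free measure on a subgraph of the half-box. So $P(G\mid\mathcal C)\le u$, and $P(G)\le u/c$.

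Statement (b) is the dual of (a). ∎

Let $I(e,r)$ be the oscillation (maximum minus minimum) of $E_p[\omega_e\mid\text{edges outside }\Lambda_r(x_e)]$. It is nonincreasing in $r$.

**Lemma 6.** For $p\in\mathcal W_n$ and dyadic $r\le R_0$,
$$\sum_{e:\,x_e\in\Lambda_r(z)}I(e,r)\le CW(n)(r/n)^y .$$

*Proof.* Put $d'=d(x_e)\wedge r$ and $s'=s(x_e)\wedge r$. By monotonicity and (2),
$$I(e,d')\le C\Delta(n)(n/d')^a.$$
We claim that
$$I(e,r)\le C(d'/s')^\alpha I(e,d').$$

We may assume that $s'/d'$ is large. Let $\bar x$ be the boundary point nearest to $x_e$. For a small $c=c(\Omega)$, the box $\Lambda_{2cs'}(\bar x)$ lies in $\Lambda_r(x_e)$ and meets the boundary in one straight segment of a single type. Suppose this segment is free; the wired case is dual.

Let $P^1$ and $P^0$ be the laws in this box with all other random edges open and closed, respectively. Then $I(e,r)\le P^1(\omega_e=1)-P^0(\omega_e=1)$. Under $P^1$, explore the open clusters of the outer boundary of the box without entering $\Lambda_{2d'}(\bar x)$.

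If they do not reach $\Lambda_{2d'}(\bar x)$, the unexplored region has free boundary conditions. The conditional probability that $e$ is open is then at most $P^0(\omega_e=1)$. Otherwise, it exceeds that number by at most $I(e,d')$. By Lemma 5(a), this second case has probability at most $C(d'/s')^\alpha$. This proves the claim.

Thus $I(e,r)\le C\Delta(n)n^af_{a,\alpha}(x_e;1,r)$, and (3) concludes. ∎

## 5. A local decomposition of the energy

For a square $B$ of side $\ell=\ell_B$, let $\widehat B$ be the set of edges of $E$ in $\Lambda_{5\ell}(x_B)$.

**Proposition 7.** Let $p\in\mathcal W_n$. Assume that, whenever $\Lambda_{2R}(x)$ has no frozen edge,
$$P_p(T(x;r,R)\mid\text{exterior})\le C_0(r/R)^b. \tag{4}$$
Then
$$H-E_pH=W(n)\sum_B(\ell_B/n)^yY_B, \tag{5}$$
where the sum is over squares of side at most $R_0$. Each $Y_B$ depends only on the edges in $\widehat B$, and for every $t$,
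$$E_p[Y_B\mid\omega_{E\setminus\widehat B}]=0,\qquad E_p[e^{t|Y_B|}\mid\omega_{E\setminus\widehat B}]\le C_t. \tag{6}$$
The constant $C_t$ depends only on $t$, $C_0$ and the fixed data.

Lemma 8 below shows that (4) always holds.

*Proof.* **Step 1: $T$ is an arm family of type $(b,\alpha)$.** The event $T$ passes to every sub-annulus that separates the two boundaries. At radii below $d(x)/8$, use (4). (If $x$ is outside the domain, $T$ is impossible at those radii.)

At radii between $4\max(r,d(x))$ and $c\min(R,s(x))$, recentre at the nearest boundary point. On a free side, $T$ implies an open crossing. On a wired side, it implies a dual crossing, since otherwise an open arc joins all open crossings. Lemma 5 applies in both cases.

The two ranges of radii have disjoint buffers, so the bounds multiply.

**Step 2: telescoping.** For a square $Q$ of side $r$, let $H_Q=\sum_{x_e\in Q}\omega_e$. Let $\Pi_Q$ be conditional expectation given the edges outside $\Lambda_{2r}(x_Q)$. Define
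$$X_Q=H_Q-\Pi_QH_Q\quad(r=1),\qquad X_Q=\sum_{Q'\text{ child of }Q}\Pi_{Q'}H_{Q'}-\Pi_QH_Q\quad(r\ge2).$$
For a child $Q'$ we have $\Lambda_r(x_{Q'})\subset\Lambda_{2r}(x_Q)$. Hence $\Pi_Q\Pi_{Q'}=\Pi_Q$ and $\Pi_QX_Q=0$. At side $R_0$, $\Pi_Q$ is the full expectation. Therefore
$$H-E_pH=\sum_QX_Q.$$
For $r\ge2$, $|X_Q|$ is at most the sum of the oscillations of the $\Pi_{Q'}H_{Q'}$. Lemma 6 gives
$$|X_Q|\le CW(n)(r/n)^y. \tag{7}$$
This also holds for $r=1$, because $W(n)\ge cn^y$.

**Step 3: localisation.** The variable $X_Q$ is a function of the edges in $\Lambda_{2r}(x_Q)$ and of the partition of $\partial\Lambda_{2r}(x_Q)$ induced by open paths outside. If $T(x_Q;2r,R)$ fails, that partition is determined by the edges of $A(x_Q;2r,R)$. Indeed, only crossing clusters of this annulus can be joined from farther away, and there is at most one.

Let $\ell(Q)$ be the least dyadic $\ell\ge r$ for which $T(x_Q;2r,4\ell)$ fails. Then $\ell(Q)\le R_0$. The event $\{\ell(Q)=\ell\}$ depends only on $A(x_Q;2r,4\ell)$. Consequently $X_Q\mathbf 1_{\ell(Q)=\ell}$ depends only on edges in $\Lambda_{4\ell}(x_Q)$, and is annihilated by $\Pi_Q$.

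For $B$ of side $\ell$, define $Y_B$ by
$$W(n)(\ell/n)^yY_B=\sum_{Q\subset B}X_Q\mathbf 1_{\ell(Q)=\ell}.$$
This gives (5), locality, and the first part of (6).

Let $M_r$ count the squares $Q\subset B$ of side $r<\ell$ for which $T(x_Q;2r,2\ell)$ occurs, and let $M_\ell=1$. By (7),
$$|Y_B|\le C\sum_{r\le\ell}(r/\ell)^{b-a}\,\big[(r/\ell)^{2-b}M_r\big].$$
Lemma 4 bounds all conditional exponential moments of each bracket. The weights are summable because $b>a$. This proves (6). ∎

**Lemma 8.** Bound (4) holds with $C_0$ independent of $n$ and of $p\in\mathcal W_n$.

This is a form of four-arm stability; for $q=2$, compare [Fe, Appendix A]. We prove it by induction on scales.

*Proof.* Write $T=T(0;r,Kr)$. Let $\tau_p(r)$ be its largest probability given an exterior, and let $\psi_p$ be the free measure on $\Lambda_{2Kr}$. By (F1), $\tau_p(r)\le C_1\psi_p(T)$ when $2Kr\le L(p)$, with $C_1$ independent of $K$.

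By (F1), (F5), (F7) and $b<\iota+c_4$, we can fix a dyadic $K$ such that
$$C_1\psi_{p_c}(T)\le\tfrac12(4K)^{-b}\quad\text{for all }r.$$
Put $\overline W(r)=\max_{\rho\le r}W(\rho)$, which is comparable to $W(r)$ by (F7). We show that, for some $m>0$ and all dyadic $r\ge2$,
$$|p-p_c|\le m/\overline W(r)\quad\Longrightarrow\quad\tau_p(r)\le(4K)^{-b}. \tag{8}$$
For $p\in\mathcal W_n$, the hypothesis of (8) holds at all $r\le cn$. So (8) gives the lemma by multiplication over scales.

Take $m$ small enough that the hypothesis implies $p\in[\frac14,\frac34]$ and $L(p)\ge2Kr$. Assume (8) at all smaller scales; this is vacuous for $r=2$. Multiplication over those scales gives (4) in $\Lambda_{2Kr}$, with a constant depending on $K$ but not on $r$ or $m$. So Proposition 7 applies to $\psi_p$ with $n=2Kr$, with constants independent of $r$ and $m$.

Call $B$ *pivotal* if, given the edges outside $\widehat B$, the occurrence of $T$ still depends on $\widehat B$. By (6),
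$$|\psi_p[\mathbf 1_TY_B]|\le C\psi_p(B\text{ pivotal}).$$
For the rest of this proof, measure $d$ and $s$ from the boundary and the eight corners of $A=A(0;r,Kr)$. Pivotality has two consequences.

- Every annulus around $\widehat B$ whose outer box lies in $A$ has two crossing clusters. Otherwise, any path through $\widehat B$ could be rerouted within that annulus.
- Consider a half-annulus in $A$, based on a side of $A$, of outer radius below $r/2$, and surrounding $\widehat B\cap A$. It has both an open and a dual crossing. Without an open crossing, the clusters meeting $\widehat B$ cannot cross $A$. Without a dual crossing, an open arc attached to that side shields $\widehat B$. In either case, $\widehat B$ would not affect the number of crossing clusters of $A$.

By (4) and Lemma 5(c), $\psi_p(B\text{ pivotal})\le Cf_{b,\alpha}(x_B;\ell_B,R_0)$. The proof of (3) applies unchanged to this geometry. Hence
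$$|\operatorname{Cov}_{\psi_p}(\mathbf 1_T,H)|\le CW(n)\sum_{\ell\le R_0}(\ell/n)^{y-(2-b)}\le C_KW(r),$$
since $y-(2-b)=b-a>0$.

This holds at every parameter between $p_c$ and $p$. Integrating
$$\frac d{dp}\psi_p(T)=\frac{\operatorname{Cov}_{\psi_p}(\mathbf 1_T,H)}{p(1-p)}$$
gives $\psi_p(T)\le\psi_{p_c}(T)+C_K'm$. A sufficiently small $m$, independent of $r$, closes the induction. ∎

## 6. Absolute continuity

### Proof of Theorem 2

**Step 1: untouched pieces vanish.** Define
$$\Sigma=\sum_B(\ell_B/n)^y\,Y_B\,\mathbf 1_{S\cap\widehat B\ne\emptyset}.$$
For $F\in\mathcal F_S$, the event $F\cap\{S\cap\widehat B=\emptyset\}$ is determined by the edges outside $\widehat B$. So (5) and (6) give
$$\operatorname{Cov}_p(\mathbf 1_F,H)=W(n)\,E_p[\mathbf 1_F\Sigma]. \tag{9}$$

**Step 2: an exponential bound.** We claim that for every $t>0$ there is $C_t$ such that
$$E_p\exp(\pm t\Sigma-C_tV)\le1. \tag{10}$$

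By (6), for $|\theta|\le\Theta$,
$$E_p[e^{\theta Y_B}\mid\omega_{E\setminus\widehat B}]\le e^{C_\Theta\theta^2}.$$
Split the squares of side $\ell$ into $121$ classes $\mathcal B_{\ell,j}$, so that the sets $\widehat B$ are disjoint within each class.

Fix a class and run the exploration. Whenever it is about to query an edge of a new $\widehat B$ from this class, reveal all of $\widehat B$. Everything revealed before that moment lies outside $\widehat B$, and $Y_B$ is known afterwards. The supermartingale property therefore gives $E_pe^{J_{\ell,j}(\theta)}\le1$, where
$$J_{\ell,j}(\theta)=\sum_{B\in\mathcal B_{\ell,j}}(\theta Y_B-C_\Theta\theta^2)\,\mathbf 1_{S\cap\widehat B\ne\emptyset}.$$

Let $\varepsilon=\min(y,2y-D)>0$. Choose weights $w_\ell\asymp(\ell/n)^\varepsilon$ with $121\sum_\ell w_\ell=1$. Put $\theta_\ell=\pm t(\ell/n)^y/w_\ell$, so that $|\theta_\ell|\le Ct=:\Theta$. By convexity,
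$$E_p\exp\Big(\sum_{\ell,j}w_\ell J_{\ell,j}(\theta_\ell)\Big)\le1.$$
The linear terms add up to $\pm t\Sigma$. At most $CN_\ell$ of the sets $\widehat B$ at scale $\ell$ meet $S$. So the subtracted terms add up to at most a constant times $\sum_\ell(\ell/n)^{2y-\varepsilon}N_\ell\le CV$. This proves (10).

**Step 3: integration across the window.** Parametrise $p$ by
$$\log\frac p{1-p}=\log\frac{p_c}{1-p_c}+\frac\lambda{W(n)}.$$
On $\mathcal W_n$, $\lambda$ ranges over an interval of length at most some constant $M'>0$.

Let $F\in\mathcal F_S$ be nonempty with $F\subset\{V\le k\}$, and put $u(\lambda)=-\log P_p(F)$. By (9), $u'=-E_p[\Sigma\mid F]$. Jensen's inequality and (10) give
$$t|u'|\le u+C_tk.$$
Apply Grönwall's inequality to $u+C_tk$. For all $p,p'\in\mathcal W_n$, with $\vartheta=e^{-M'/t}$,
$$P_p(F)\le e^{C_tk}P_{p'}(F)^\vartheta .$$

Take $t$ large, so that $\vartheta>1/2$. Splitting an arbitrary $F\in\mathcal F_S$ according to $k-1<V\le k$ gives
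$$P_p(F)\le P_{p'}(F)^{2\vartheta-1}\sum_{k\ge1}e^{C_tk}P_{p'}(V>k-1)^{1-\vartheta}.$$
For $p'=p_c$, the sum is bounded by hypothesis. Taking $F=\{V>k\}$ then shows that every exponential moment of $V$ is bounded uniformly over the window. So the sum is bounded for every $p'\in\mathcal W_n$.

Since $t$ is arbitrary, for each $\eta\in(0,1)$ we obtain
$$P_p(F)\le C_\eta P_{p'}(F)^{1-\eta}\qquad(F\in\mathcal F_S,\ \ p,p'\in\mathcal W_n). \tag{11}$$

**Step 4: moments and limits.** Let $Z=dP_p/dP_c$ on $\mathcal F_S$.

For $F=\{Z>z\}$, (11) gives $zP_c(F)\le C_\eta P_c(F)^{1-\eta}$. Hence $P_c(Z>z)\le Cz^{-1/\eta}$.

For $F=\{Z<1/z\}$, it gives $P_c(F)\le C_\eta(P_c(F)/z)^{1-\eta}$. Hence $P_c(Z<1/z)\le Cz^{-(1-\eta)/\eta}$.

This bounds all positive and negative moments.

Tightness of $X_n$ under $P_{p_n}$ follows from (11). Given a subsequential limit $\mu$, pass to a further subsequence along which $(X_n,Z_n)$ converges in $P_c$-law to some $(X,Z)$. By uniform integrability, $\mu[h]=E[h(X)Z]$ for bounded continuous $h$. Thus $d\mu/d\nu=E[Z\mid X]$. By Fatou's lemma and Jensen's inequality, this density has all positive and negative moments. ∎

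### Proof of Theorem 1(1)

By (1), choose $D$ and $\beta>0$ with
$$2-\chi<2-\beta<D<2(2-\iota).$$
Follow $\gamma$, querying the edges whose midpoints it visits. Then $\mathcal F_S=\sigma(\gamma)$.

Let $\mathcal E(x;r,R)$ be the event that $A(x;r,R\wedge d(x)/4)$ has both an open and a dual crossing. It is taken to be certain if this annulus is empty. By (F1) and (F7), these events form an arm family of type $(\beta,0)$ under $P_c$.

The interface has an open path on one side and a dual path on the other, and both reach the boundary. Hence every square $Q$ counted by $N_r$ satisfies $\mathcal E(x_Q;2r,4R_0)$. Lemma 4 bounds every exponential moment of $(r/n)^{2-\beta}N_r$. Since $D>2-\beta$, the same holds for $V$. Theorem 2 and (F6) conclude. ∎

### Proof of Corollary 3

For $q=2$, we have $2(2-\iota)=2$. Explore the boundary cluster together with all edges incident to it. Repeat the last proof with a single open crossing in place of two crossings. By (F1), these events form an arm family of type $(\beta,0)$ for some $\beta\in(0,1)$. Take $D\in(2-\beta,2)$.

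For $q>2$, we have $\iota<1$. Take $S=E$ and $2<D<2(2-\iota)$. Then $N_r\le C(n/r)^2$, so $V$ is bounded. ∎

## 7. Proof of Theorem 1(2)

Now $q<q_*$, so we can choose $D$ with $2(2-\iota)<D<2-\chi$. Put $m=\lfloor n^D\rfloor$ and $h=1/(MW(n))$. By (F7), $h^2m\to\infty$. Let $S$ be the exploration of $\gamma$. We use a lattice version of the test in [NW].

**The critical interface is long.** We show that $P_c(|S|\ge m)\to1$.

Let $U_\rho$ be the half-annulus of radii $\rho$ and $4\rho$ around the starting point of $\gamma$, with $\rho\le cn$. One of its flat sides is wired and the other is free. Fix a box of side $\rho/10$ in the middle of $U_\rho$. Let $K_\rho$ count the edges $e$ of this box such that, within $U_\rho$,

- an endpoint of $e$ is joined to the wired side by an open path, and
- an endpoint of the dual edge is joined to the free side by a dual path.

Every such edge belongs to $S$.

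Condition on all edges outside $U_\rho$. By (F1) and (F4), $E_cK_\rho\ge c\rho^2\pi_2(1,\rho)$. By (F1), (F4) and (F7),
$$E_cK_\rho^2\le C\rho^2\sum_{r\le\rho\text{ dyadic}}r^2\pi_2(1,r)^2\pi_2(r,\rho)\le C\big(\rho^2\pi_2(1,\rho)\big)^2 .$$
By the Paley–Zygmund inequality, $K_\rho\ge c\rho^2\pi_2(1,\rho)$ with conditional probability at least $c$.

For small $\varepsilon>0$ and large $n$, this lower bound exceeds $m$ whenever $\rho\ge n^{1-\varepsilon}$. The number of disjoint half-annuli with $n^{1-\varepsilon}\le\rho\le cn$ tends to infinity. The claim follows.

**The test.** Suppose $p_n\ge p_c+h$; the other case follows by reversing signs. Condition on any set of edges other than $e$. By FKG and finite energy, the conditional covariance of $\omega_e$ and $H$ is at least the conditional variance of $\omega_e$, which is bounded below near $p_c$. Integrating from $p_c$ to $p_c+h$ and using monotonicity gives
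$$P_{p_n}(\omega_e=1\mid\cdot)\ge P_c(\omega_e=1\mid\cdot)+c_0h.$$

Let $e_1,e_2,\dots$ be the queried edges, and put
$$X=\sum_{i\le m\wedge|S|}\big(\omega_{e_i}-P_c(\omega_{e_i}=1\mid\text{previous answers})\big).$$
Under $P_c$, $X$ is the final value of a centred martingale with variance at most $m$. Under $P_{p_n}$, it is such a variable plus a drift of at least $c_0h(m\wedge|S|)$.

The event $F=\{|S|\ge m,\ X\le c_0hm/2\}$ is determined by $\gamma$. By Chebyshev's inequality,
$$P_c(F)\ge P_c(|S|\ge m)-\frac4{c_0^2h^2m}\to1,\qquad P_{p_n}(F)\le\frac4{c_0^2h^2m}\to0 .\qquad∎$$
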